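\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,indentfirst,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathrm{dist}}

\title{\Large\bf Polynomial Growth Harmonic Functions on Stationary Random Graphs of Polynomial Volume Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the degrees in which polynomial volume growth alone forces the harmonic functions of polynomial growth on a stationary random graph to form a finite dimensional space. If the volume grows with order $D$, then almost surely the space of harmonic functions of growth $d<2$ has dimension at most $1+D/(2-d)$. No volume doubling, Poincar\'e inequality or moment condition is assumed. The bound is attained by weighted graphs for every $1\le d<2$, and for $d=1$ it is the bound $D+1$ known on manifolds of nonnegative Ricci curvature. At $d=2$ finite dimensionality fails, even for a graph of degree at most four in which every ball of radius $R$ has at most $R^{2+o(1)}$ vertices. This answers a question raised by Benjamini, Duminil-Copin, Kozma and Yadin.
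\end{abstract}

\section{Introduction}

Kleiner's proof \cite{Kl} of Gromov's theorem \cite{Gr} rests on the fact that, on a Cayley graph of polynomial volume growth, the harmonic functions of a given polynomial growth form a finite dimensional space. Hua and Jost \cite{HJ} bounded its dimension by $Cd^{D-1}$, where $d$ is the growth of the functions and $D$ that of the volume. They extended the bound to roughly isometric graphs and asked on which further graphs the dimension can be controlled. A natural candidate is the class of stationary random graphs. It contains Cayley graphs, clusters of invariant percolations and local limits of finite graphs. Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY} raised the question whether finite dimensionality persists for stationary random graphs of polynomial volume growth. In this paper we show that it does for $d<2$, with an optimal estimate, and that it does not for $d\ge2$.

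The subject goes back to Yau's conjecture on manifolds of nonnegative Ricci curvature. Li and Tam \cite{LT} proved that if such a manifold has volume growth $O(R^D)$, then its harmonic functions of linear growth span a space of dimension at most $D+1$. Colding and Minicozzi \cite{CM1} proved finite dimensionality in all degrees from volume doubling and the Poincar\'e inequality, and the optimal order in $d$ was found in \cite{CM2,Li}. Delmotte \cite{De} transferred the argument to graphs. The exact dimensions on groups are now known \cite{MPTY}, and there is recent progress on graphs with nonnegative discrete curvature \cite{GHH,OR}.

For random graphs, finite dimensionality was proved in \cite{BDKY} under anchored forms of volume doubling and of the Poincar\'e inequality. It was also shown there that the harmonic functions of linear growth on the supercritical percolation cluster of $\Z^D$ have dimension $D+1$. Armstrong and Dario \cite{AD} settled all degrees on that cluster. Bella, Fehrman and Otto \cite{BFO} treated subquadratic growth for degenerate coefficients on $\R^D$, under moment conditions on the coefficients and their inverses. All these results use a regularity that a general stationary graph does not have. Under growth hypotheses alone, the best result we know is that of Ganguly, Lee and Peres \cite{GLP}, building on \cite{BDKY}: annealed polynomial growth rules out nonconstant harmonic functions of \emph{sublinear} growth.

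A \emph{network} is a connected, locally finite graph $G=(V,E)$ with edge weights $c(x,y)=c(y,x)>0$. A graph is regarded as a network with unit weights. Put $c(x)=\sum_{y\sim x}c(x,y)$ and $c(A)=\sum_{x\in A}c(x)$. The random walk $(X_t)$ has transition probabilities $p(x,y)=c(x,y)/c(x)$, and $u$ is \emph{harmonic} if $u(x)=\sum_yp(x,y)u(y)$ for all $x$. Fix a root $\rho$, let $\dist$ be the graph distance, and let $B(R)$ be the closed ball of radius $R$ about $\rho$. Define
\[
H^d(G):=\{u:V\to\R \mid u \text{ is harmonic},\ |u(x)|\le C_u(1+\dist(\rho,x))^d\}.
\]
We say that $G$ has \emph{growth order at most $D$} if, along some sequence of integers $R\to\infty$,
\begin{equation}\label{growth}
\max\{|B(R)|,c(B(R))\}\le R^{O(1)},\qquad \min\{|B(R)|,c(B(R))\}\le R^{D+o(1)}.
\end{equation}
Thus the volume may be measured either by the number of vertices or by the weight. For a graph of bounded degree, \eqref{growth} says that $\liminf_R\log|B(R)|/\log R\le D$. A random rooted network is \emph{stationary} if $(G,\rho)$ and $(G,X_1)$ have the same law up to isomorphism, where $X_0=\rho$; see \cite{BC,BDKY}.

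\begin{theorem}\label{main}
Let $(G,\rho)$ be a stationary random network. Almost surely the following holds. If $G$ has growth order at most $D<\infty$, then $H^d(G)$ consists of the constants for $d<1$, and
\begin{equation}\label{bound}
\dim H^d(G)\le 1+\frac{D}{2-d}\qquad\text{for } 1\le d<2.
\end{equation}
\end{theorem}

In particular $\dim H^1(G)\le D+1$. This is the estimate of Li and Tam, with curvature replaced by stationarity. Stationarity cannot be dropped: on the comb in $\Z^2$, each tooth carries its own Lipschitz harmonic function. For Cayley graphs we obtain a new proof of the case $d=1$ of Kleiner's theorem, which is the case needed for Gromov's theorem. The theorem also applies to every invariant percolation, and to all invariant conductances of finite mean, on a group of polynomial growth (Corollary \ref{perc}). The assertion for $d<1$ is contained in \cite{GLP} for graphs of annealed polynomial growth.

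The proof does not follow the Colding--Minicozzi scheme. If $\dim H^d(G)>N$, then by the ergodic theorem the walk spends most of its time at vertices near which $N$ harmonic functions of growth $d$ are quantitatively independent. We show that in any graph the walk can spend only about
\[
R^d\cdot(\text{volume})^{1/N}
\]
steps at such vertices before it leaves $B(R)$ (Lemma \ref{occ}). On the other hand, it needs $R^{2-o(1)}$ steps to leave. Hence $2\le d+D/N$.

The occupation estimate is modelled on the contact set argument of Alexandrov, Bakelman and Pucci and on Krylov's estimate \cite{Kr}; see \cite{La,KT} for lattice versions. Those arguments touch a function by linear functions. Here there are no coordinates, and the $N$ functions differ from vertex to vertex. We touch instead by one random harmonic function whose boundary values are independent stable variables. The use of stable variables to detect $\ell^1$ norms is borrowed from the theory of random projections \cite{In}.

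In the second half of the paper we show that Theorem \ref{main} cannot be improved.

\begin{theorem}\label{sharp}
Let $1\le d<2$ and let $N\ge1$ be an integer.
\begin{enumerate}
\item[(a)] There is a stationary random network of growth order at most $N(2-d)$ with $\dim H^d=N+1$ almost surely.
\item[(b)] There is a stationary random graph of bounded degree and of growth order at most $1+(N-1)(2-d)$ with $\dim H^d\ge N+1$ almost surely.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{fail}
There is a stationary random graph with degrees at most $4$, in which all balls of radius $R$ have at most $R^{2+o(1)}$ vertices, with a deterministic $o(1)$, and such that $\dim H^2=\infty$ almost surely.
\end{theorem}

Together, for $D\ge1$, these theorems give the largest possible value of $\dim H^d$ on stationary random networks of growth order at most $D$:
\[
1\quad (d<1),\qquad 1+\Big\lfloor\frac{D}{2-d}\Big\rfloor\quad(1\le d<2),\qquad \infty\quad(d\ge2).
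\]
For the last value, the proof of Theorem \ref{fail} also provides a network of growth order at most $1$.

Two points are not decided here. For unweighted graphs of bounded degree and $1<d<2$, our examples give the lower bound $2+\lfloor (D-1)/(2-d)\rfloor$, which does not match \eqref{bound} exactly. Also, \cite{BDKY} asks specifically about the uniform infinite planar quadrangulation. Theorem \ref{fail} shows that finite dimensionality in large degrees cannot be deduced there from stationarity and volume growth alone.

\section{Preliminaries and Notations}

Much of the proof does not use reversibility. An \emph{environment} is a connected, locally finite graph with a transition kernel $p$ such that $p(x,y)>0$ exactly when $x\sim y$. Harmonic functions, $H^d(G)$ and stationarity are defined as for networks. We write $Pu(x)=\sum_yp(x,y)u(y)$, and $\PP_x,\EE_x$ for the law and expectation of the walk started at $x$ in a fixed environment. On a finite graph all harmonic functions are constant, so we only consider infinite graphs.

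Reversibility enters through the Varopoulos--Carne bound \cite{Va,Ca}, \cite[Theorem 13.4]{LP}. In every network,
\begin{equation}\label{VC}
\PP_x(X_t=y)\le 2\sqrt{c(y)/c(x)}\;e^{-\dist(x,y)^2/2t}.
\end{equation}

\begin{lemma}\label{exit}
Let $G$ be a network, let $0<a\le\frac12$ and $0<\epsilon<1$. Along a sequence of radii satisfying \eqref{growth}, the probability that the walk from $\rho$ leaves $B(aR)$ within $R^{2-\epsilon}$ steps tends to $0$.
\end{lemma}
\begin{proof}
Sum \eqref{VC} over $t\le R^{2-\epsilon}$ and over the vertices $y$ at distance $\lfloor aR\rfloor+1$ from $\rho$. By \eqref{growth} the sum is at most $R^{O(1)}\exp(-a^2R^\epsilon/2)$.
\end{proof}

For $0<\alpha<1$, a \emph{positive $\alpha$-stable} variable is a random variable $\xi>0$ with $\EE e^{-\lambda\xi}=e^{-\lambda^\alpha}$ for $\lambda\ge0$. Its characteristic function satisfies
\begin{equation}\label{char}
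|\EE e^{it\xi}|=\exp\big(-\cos(\pi\alpha/2)|t|^\alpha\big),
\end{equation}
see \cite[XIII.6 and XVII.3]{Fe}. Fix $q_\alpha$ with $\PP(\xi<q_\alpha)\ge\frac12$.

\begin{lemma}\label{stable}
Let $S$ be a finite set and let $(\xi_z)_{z\in S}$ be independent positive $\alpha$-stable variables.
\begin{enumerate}
\item[(i)] If $\nu$ is a probability measure on $S$, then $\sum_z\nu(z)\xi_z<q_\alpha|S|^{1/\alpha-1}$ with probability at least $\frac12$.
\item[(ii)] Let $f_1,\dots,f_N:S\to\R$ and $M>0$ satisfy $\|\sum_jt_jf_j\|_{\ell^1}\ge|t|_\infty/M$ for all $t\in\R^N$. Then the vector $Z=(\sum_zf_j(z)\xi_z)_{j\le N}$ has a density bounded by $C(N,\alpha)M^N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By the Laplace transform, the sum has the law of $(\sum_z\nu(z)^\alpha)^{1/\alpha}\xi$. H\"older's inequality gives $\sum_z\nu(z)^\alpha\le|S|^{1-\alpha}$.

(ii) Put $f=\sum_jt_jf_j$. Since $\alpha<1$, we have $\sum_z|f(z)|^\alpha\ge\|f\|_{\ell^1}^\alpha$. By \eqref{char},
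\[
|\EE e^{it\cdot Z}|\le\exp\big(-\cos(\pi\alpha/2)(|t|_\infty/M)^\alpha\big).
\]
The integral of the right side over $\R^N$ is a constant times $M^N$. The claim follows by Fourier inversion.
\end{proof}

The next definition makes the inequality $\dim H^d(G)>N$ quantitative at a vertex.

\begin{definition}\label{good}
Let $N,K\ge1$ be integers and $d\ge0$. A vertex $x$ is \emph{$(N,d,K)$-good} if there are vertices $y_1,\dots,y_N$ and harmonic functions $u_1,\dots,u_N$ on $G$ such that:
\begin{enumerate}
\item[(i)] each $y_j$ can be reached from $x$ in at most $K$ steps, each of transition probability at least $1/K$;
\item[(ii)] $u_i(x)=0$ and $u_i(y_j)=\delta_{ij}$;
\item[(iii)] $|u_i(z)|\le K(1+\dist(x,z))^d$ for all $z\in V$.
\end{enumerate}
\end{definition}

This is a measurable property of $(G,x)$. Indeed, there are finitely many choices of the $y_j$, so by a diagonal argument $x$ is good if and only if such functions exist on every finite ball about $x$, harmonic in its interior. For a given ball this is a closed condition on the transition probabilities.

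\begin{lemma}\label{freq}
Let $(G,\rho)$ be a stationary environment or network, and fix $N$ and $d$. Let $A_K$ be the set of $(N,d,K)$-good vertices; in a network we also require $c(x)\ge1/K$ for $x\in A_K$. Almost surely, if $\dim H^d(G)>N$, then for every $\eta>0$ there is $K$ such that
\begin{equation}\label{bad}
\EE_\rho\,\big|\{t<n: X_t\notin A_K\}\big|\le\eta n\qquad\text{for all large }n.
\end{equation}
\end{lemma}
\begin{proof}
The sets $A_K$ increase with $K$. If $\dim H^d(G)\le N$, they are empty. If $\dim H^d(G)>N$, their union is $V$. To see this, take an $N$-dimensional subspace of $H^d(G)$ consisting of functions that vanish at $x$. Choose $y_1,\dots,y_N$ so that evaluation at these points is an isomorphism onto $\R^N$, and take the dual basis.

The sequence of rooted isomorphism classes $(G,X_t)$, $t\ge0$, is stationary. Let $\mathcal I$ be its invariant $\sigma$-field. By Birkhoff's theorem, the proportion of times $t<n$ with $X_t\in A_K$ converges almost surely to $\varphi_K=\PP(X_0\in A_K\mid\mathcal I)$. The event $\{\dim H^d(G)>N\}=\bigcup_K\{X_0\in A_K\}$ does not depend on the root, so it belongs to $\mathcal I$. Hence $\varphi_K\uparrow1$ almost surely on this event. Now condition on $(G,\rho)$ and apply bounded convergence, first in $K$ and then in $n$.
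\end{proof}

\section{Occupation estimate and optimal dimension estimate}

In this section we bound the time which the walk can spend at good vertices, and deduce Theorem \ref{main}. The bound holds in every environment and needs no stationarity.

\begin{lemma}[Occupation estimate]\label{occ}
Let $(G,\rho)$ be an environment and $R\ge2K+2$ an integer. Let $S$ be the sphere of radius $R$ about $\rho$ and $\tau$ its hitting time. Let $A\subset B(R/2)$ consist of $(N,d,K)$-good vertices. Then for every $0<\alpha<1$,
\begin{equation}\label{occeq}
\EE_\rho\sum_{t<\tau}\one_A(X_t)\le C(N,d,K,\alpha)\,R^d\,|A|^{1/N}\,|S|^{1/\alpha-1}.
\end{equation}
\end{lemma}
\begin{proof}
For $x\in B(R)$ put
\[
F(x)=\EE_x\sum_{t<\tau}\one_A(X_t),\qquad \nu_x(z)=\PP_x(X_\tau=z).
\]
Then $F=0$ on $S$ and $F-PF=\one_A$ on $B(R-1)$. We may assume $F(\rho)>0$. For each $x\in A$, fix vertices $y_j$ and functions $u_i$ as in Definition \ref{good}. The paths from $x$ to the $y_j$ stay in $B(R-1)$.

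Let $(\xi_z)_{z\in S}$ be independent positive $\alpha$-stable variables, and define
\[
h(x)=\sum_{z\in S}\nu_x(z)\xi_z,\qquad \kappa=\frac{F(\rho)}{q_\alpha|S|^{1/\alpha-1}},\qquad \Phi=F-\kappa h.
\]
The function $h$ is positive on $B(R)$ and harmonic on $B(R-1)$. Hence $\Phi<0$ on $S$, and $\Phi-P\Phi=\one_A$ on $B(R-1)$.

\emph{Step 1. With probability at least $\frac12$, the maximum of $\Phi$ over $B(R)$ is attained in $A$.} By Lemma \ref{stable}(i), $\Phi(\rho)>0$ with probability at least $\frac12$. In that case no maximum point lies on $S$. At a maximum point outside $A$ we have $\Phi=P\Phi$, so all its neighbours are maximum points too. If $A$ contained no maximum point, the maximum would therefore spread to $S$, a contradiction.

\emph{Step 2. A given $x\in A$ is a maximum point with probability at most $C(R^d/\kappa)^N$.} Suppose that $x$ is a maximum point, and put $g=\Phi(x)-\Phi$. Then $g\ge0$ on $B(R)$, $g(x)=0$, and $Pg\le g+1$ on $B(R-1)$. If $z\in B(R-1)$ and $p(z,y)\ge1/K$, it follows that $g(y)\le K(g(z)+1)$. Following the path from $x$ to $y_j$, we get
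\[
0\le g(y_j)\le K+K^2+\dots+K^K\le K^{K+1}.
\]
But $g(y_j)=F(x)-F(y_j)+\kappa(h(y_j)-h(x))$, and $F$ is deterministic. So if $x$ is a maximum point, the vector
\[
Z=\big(h(y_j)-h(x)\big)_{j\le N}
\]
lies in a deterministic cube of side $K^{K+1}/\kappa$.

The $j$-th coordinate of $Z$ is $\sum_zf_j(z)\xi_z$, where $f_j=\nu_{y_j}-\nu_x$. Since $u_i$ is harmonic,
\[
\sum_{z\in S}f_j(z)u_i(z)=u_i(y_j)-u_i(x)=\delta_{ij}.
\]
Moreover $|u_i|\le M:=K(1+2R)^d$ on $S$. Therefore, for $t\in\R^N$ and every $i$,
\[
|t_i|=\Big|\sum_{z\in S}u_i(z)\sum_jt_jf_j(z)\Big|\le M\Big\|\sum_jt_jf_j\Big\|_{\ell^1}.
\]
By Lemma \ref{stable}(ii), $Z$ has a density bounded by $C(N,\alpha)M^N$. Multiplying by the volume of the cube proves Step 2.

The two steps give $\frac12\le C|A|(R^d/\kappa)^N$, that is, $\kappa\le C'R^d|A|^{1/N}$. By the definition of $\kappa$, this is \eqref{occeq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
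Fix a realization for which the conclusion of Lemma \ref{freq} holds for all $N$ and all rational $d\ge0$. Since $H^d(G)$ increases with $d$, it is enough to treat such $d$. Let $R$ run through a sequence as in \eqref{growth}, and choose $Q$ with $|B(R)|\le R^Q$ along it. Fix $0<\epsilon<1$ and put $n=\lfloor R^{2-\epsilon}\rfloor$.

Suppose that $d<2$ and $\dim H^d(G)>N\ge1$. Take $K$ as in Lemma \ref{freq} for $\eta=\frac14$, and let $A=A_K\cap B(R/2)$. Then
\begin{equation}\label{sizeA}
|A|\le\min\{|B(R)|,K\,c(B(R))\}\le R^{D+o(1)}.
\end{equation}
By Lemma \ref{exit}, for large $R$ the walk stays in $B(R/2)$ for $n$ steps with probability at least $\frac12$. Together with \eqref{bad}, this shows that the left side of \eqref{occeq} is at least $n-n/4-n/2=n/4$. Comparing exponents in \eqref{occeq}, we obtain
\[
2-\epsilon\le d+\frac DN+Q\Big(\frac1\alpha-1\Big).
\]
Letting $\epsilon\to0$ and $\alpha\to1$ gives $N\le D/(2-d)$. This proves \eqref{bound}.

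Now suppose that $\dim H^d(G)>1$. We show that $d\ge1$. Fix $k\ge2$, and consider the environment on the Cartesian power $G^k$ in which a uniformly chosen coordinate makes one step of the walk. Its root is $(\rho,\dots,\rho)$. Take $K$ as in Lemma \ref{freq} for $N=1$ and $\eta=1/(4k^2)$.

Let $x=(x_1,\dots,x_k)$ with all $x_a\in A_K$, and let $y_a,u_a$ be the data of Definition \ref{good} for $x_a$. For $a<b$, the function $z\mapsto u_a(z_a)u_b(z_b)$ is harmonic on $G^k$ and vanishes at $x$. Let $y^{ab}$ be obtained from $x$ by replacing $x_a,x_b$ with $y_a,y_b$. The function indexed by $(a,b)$ equals $1$ at $y^{ab}$ and $0$ at the other points of this form. Hence $x$ is $\big(\binom k2,2d,kK^2\big)$-good.

Each coordinate follows the walk on $G$, with independent holding times of mean $k$. By \eqref{bad}, the expected number of times $t<n$ at which some coordinate is outside $A_K$ is at most $k\cdot k\eta n=n/4$. By Lemma \ref{exit} with $a=1/(2k)$, for large $R$ the walk on $G^k$ stays within distance $R/2$ of the root for $n$ steps with probability at least $\frac12$. Apply Lemma \ref{occ} in $G^k$ to the points of $A_K^k$ within distance $R/2$ of the root. By \eqref{sizeA} there are at most $R^{kD+o(1)}$ of them, and the sphere has at most $R^{kQ}$ points. As before we get
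\[
2\le 2d+\frac{kD}{\binom k2}=2d+\frac{2D}{k-1}.
\]
Letting $k\to\infty$ gives $d\ge1$.
\end{proof}

The exponent $2$ in \eqref{bound} came only from Lemma \ref{exit}. The argument therefore covers nonreversible walks, and it reaches higher degrees when the walk is subdiffusive.

\begin{theorem}\label{beta}
Let $(G,\rho)$ be a stationary environment. Almost surely the following holds. Suppose that, along some sequence $R\to\infty$, we have $|B(R)|\le R^{D+o(1)}$ and the walk from $\rho$ stays in $B(R/2)$ for $R^\beta$ steps with probability at least $\frac12$. Then
\[
\dim H^d(G)\le1+\frac D{\beta-d}\qquad\text{for all }0\le d<\beta.
\]
\end{theorem}
\begin{proof}
Repeat the proof of \eqref{bound} with $n=\lfloor R^\beta\rfloor$, using $|A|\le|B(R)|$ in place of \eqref{sizeA}.
\end{proof}

As an application we return to the groups considered in \cite{HJ}. No independence, ergodicity or lower bound on the weights is required.

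\begin{corollary}\label{perc}
Let $\Gamma$ be a Cayley graph whose balls satisfy $|B^\Gamma(R)|\le CR^D$ for $R\ge1$. Let $c\ge0$ be random edge weights of finite mean whose law is invariant under the group. Then almost surely every connected component $G$ of $\{c>0\}$ satisfies \eqref{bound}. In particular, every cluster of every invariant percolation on $\Z^D$ has $\dim H^1\le D+1$.
\end{corollary}
\begin{proof}
Let $o$ be the identity. Bias the law by $c(o)$ and take the component of $o$, rooted at $o$. This network is stationary. Indeed, for an isomorphism invariant function $f\ge0$, translation by $s^{-1}$ gives
\[
\EE\sum_{s\sim o}c(o,s)f(G,s)=\EE\sum_{s\sim o}c(s^{-1},o)f(G,o)=\EE\,c(o)f(G,o).
\]
Its balls are contained in those of $\Gamma$, and $\liminf_R R^{-D}c(B^\Gamma(R))<\infty$ almost surely by Fatou's lemma. So it has growth order at most $D$, and Theorem \ref{main} applies. By invariance the conclusion holds for the component of every vertex.
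\end{proof}

Growth is measured here in the metric of the component. A function of growth $d$ in the word metric also has growth $d$ in that metric, so the corollary covers both conventions.

\section{Layered networks and sharpness of the dimension estimate}

In this section we prove Theorems \ref{sharp} and \ref{fail}. Hierarchical constructions of stationary graphs with unusual properties are familiar; see for instance \cite{BC,GLP}. Ours starts from a lattice of high dimension and replaces rare layers of edges by long paths of small weight. This lowers the volume growth but keeps one explicit harmonic function for each direction. We then remove the weights by passing to a larger graph.

For an integer $L\ge1$ and $H\in\{0,1,\dots,\infty\}$, an \emph{$(L,H)$-wire} is a path $v_0,\dots,v_L$ with heights and weights
\begin{equation}\label{wire}
\begin{aligned}
h(v_j)&=\min\big\{H,\lfloor\log_2(1+\min\{j,L-j\})\rfloor\big\},\\
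c(v,w)&=2^{-\min\{h(v),h(w)\}}\qquad(v\sim w).
\end{aligned}
\end{equation}
The ends have height $0$, and the heights of neighbours differ by at most $1$. Comparison with the harmonic series shows that the total weight of the wire is at most $C(\log(2L)+L2^{-H})$. Its total resistance $\sum1/c$ is at most $L2^H$.

Let $I$ be a finite or countable set of directions and $\Lambda=\bigoplus_{i\in I}\Z e_i$. An \emph{$i$-line} is a set $x+\Z e_i$. Let $\omega_i$, $i\in I$, be independent Haar distributed $2$-adic integers. The \emph{level} of the edge $\{x,x+e_i\}$ is the $2$-adic valuation $v_2(x_i+\omega_i)$. Almost surely all levels are finite, and a given edge has level $k$ with probability $2^{-k-1}$. We shall use that
\begin{equation}\label{level}
\text{among $2^k$ consecutive edges of a line, exactly one has level at least $k$.}
\end{equation}
A \emph{layered network} is obtained by selecting a family of lines, by a translation equivariant rule depending on $\omega$, and replacing each of their edges by a wire that depends only on its direction and level. We require the result to be connected and locally finite, with every point of $\Lambda$ as a vertex.

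\begin{lemma}\label{layer}
Let $G$ be a layered network in which the wires at $0$ have finite expected total weight.
\begin{enumerate}
\item[(i)] After an absolutely continuous change of measure, $G$ with its heights can be rooted so as to be stationary.
\item[(ii)] For $i\in I$, let $u_i(0)=0$, let $u_i$ be constant on the wires of all other directions, and let it increase by $1/c(e)$ along each edge $e$ of an $i$-wire, in the direction of $e_i$. Then the $u_i$ are harmonic, and together with $1$ they are linearly independent.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Assign to each $x\in\Lambda$ the vertex $x$ and the interior vertices of the wires from $x$ to $x+e_i$, $i\in I$. Let $W$ be the set assigned to $0$. Then $\EE\,c(W)<\infty$. Bias the law by $c(W)$, and choose $\rho\in W$ with probability proportional to $c(\rho)$. For an isomorphism invariant function $f\ge0$,
\[
\EE\sum_{v\in W}\sum_{w\sim v}c(v,w)f(G,w)=\EE\sum_{w\in W}c(w)f(G,w).
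\]
This follows by splitting the left side according to the lattice point to which $w$ is assigned, and translating that point to $0$. The identity says that $(G,\rho)$ is stationary.

(ii) All $i$-wires between $\{x_i=t\}$ and $\{x_i=t+1\}$ are identical. So $u_i$ is well defined, and on $\Lambda$ it is a strictly increasing function of $x_i$ alone. This gives the independence. The current of $u_i$ is $1$ along every selected $i$-line and $0$ elsewhere, so $u_i$ is harmonic.
\end{proof}

Let $\Sigma=\bigoplus_{m\ge1}\Z/2\Z$, and let $\Sigma_h$ be the subgroup spanned by the first $h$ summands. Given a layered network $G$, define a graph $\widetilde G$ as follows. Its vertices are the pairs $(v,\sigma)$, where $v\in V$ and $\sigma$ is a coset of $\Sigma_{h(v)}$. Two vertices $(v,\sigma)$ and $(w,\sigma')$ are adjacent if $v\sim w$ and one of the cosets contains the other.

\begin{lemma}\label{lift}
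Suppose that the heights in $G$ are unbounded.
\begin{enumerate}
\item[(i)] $\widetilde G$ is connected. A vertex over a lattice point has the degree of that point, and every other vertex has degree at most $4$.
\item[(ii)] $H^d(G)$ embeds in $H^d(\widetilde G)$. If $G$ with its heights is stationary, then so is $\widetilde G$, rooted over $\rho$.
\item[(iii)] Let $B$ be a ball in $G$ with centre $v$ and maximal height $h^*$. A ball of the same radius in $\widetilde G$, centred over $v$, has at most $\sum_{w\in B}2^{h^*-h(w)}\le2^{h^*}c(B)$ vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $s\in\Sigma$, the map $v\mapsto(v,s+\Sigma_{h(v)})$ is a copy of $G$ in $\widetilde G$. These copies cover $\widetilde G$, and any two meet over a vertex of large height. So $\widetilde G$ is connected.

Over a neighbour $w$ of $v$, the vertex $(v,\sigma)$ has two neighbours if $h(w)<h(v)$, and one otherwise. This gives the degrees. By \eqref{wire} this number equals $2^{h(v)}c(v,w)$, so simple random walk on $\widetilde G$ projects to the walk on $G$. Hence harmonic functions lift. The projection does not increase distances, so growth bounds lift too. The group $\Sigma$ acts on $\widetilde G$ by automorphisms, transitively on each fibre. The isomorphism class of $(\widetilde G,(v,\sigma))$ therefore depends only on $(G,h,v)$, which gives stationarity.

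Finally, along a path that projects into $B$, all cosets stay inside one coset of $\Sigma_{h^*}$. That coset contains $2^{h^*-h(w)}$ cosets of $\Sigma_{h(w)}$, and $2^{-h(w)}\le c(w)$.
\end{proof}

The volume and growth bounds below hold for all large radii. They are unaffected by a change of root, so we centre balls at $0$.

\begin{proof}[Proof of Theorem \ref{sharp}]
For $d=1$ take $\Z^N$. Let $1<d<2$ and put $\theta=1/(2-d)>1$, so that $\theta d=2\theta-1$. Take $I=\{1,\dots,N\}$, select all lines, and replace each edge of level $k$ by an $(L_k,H_k)$-wire, where
\[
L_k=\big\lceil2^{\theta k-\sqrt k}\big\rceil,\qquad H_k=\max\big\{0,\big\lceil\log_2\big((k+1)^2\,2^{-k}L_k\big)\big\rceil\big\}.
\]
The sequence $L_k$ is nondecreasing. A wire of level $k$ has total weight
\[
w_k\le C\big(k+1+2^k(k+1)^{-2}\big).
\]
Thus $\sum_k2^{-k}w_k<\infty$, and Lemma \ref{layer} applies.

Let $k=k(R)$ be the highest level of a wire that meets $B(R)$. It tends to infinity with $R$. By the Borel--Cantelli lemma, almost surely for all large $k$ and all $i$, no edge $\{x,x+e_i\}$ with $|x_i|\le2^k/k^2$ has level $k$ or more. A path from $0$ to a wire of level $k$ therefore crosses at least $2^k/k^2-1$ consecutive layers in one direction. By \eqref{level}, it traverses a whole wire of some level $j$ with $2^j\ge2^k/(4k^2)$. Hence, for large $R$,
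\begin{equation}\label{Rk}
R\ge C^{-1}k^{-2\theta}\,2^{\theta k-\sqrt k},\qquad\text{and so}\qquad 2^k\le R^{1/\theta+o(1)}.
\end{equation}

In each direction, the wires meeting $B(R)$ lie in fewer than $2^{k+1}$ consecutive layers, all of level at most $k$. At most $2^{k-j}$ of these layers have level $j$. Consequently
\[
c(B(R))\le C\,2^{k(N-1)}\sum_{j\le k}2^{k-j}w_j\le C\,2^{kN}\le R^{N(2-d)+o(1)}.
\]
Also $|B(R)|\le CR^{N+1}$. So $G$ has growth order at most $N(2-d)$.

Since $2^{H_j}\le1+2(j+1)^22^{-j}L_j$ and $\theta>1$, on $B(R)$ we have
\[
|u_i|\le\sum_{j\le k}2^{k-j}L_j2^{H_j}\le Ck^3\,2^{(2\theta-1)k-2\sqrt k}.
\]
On the other hand, \eqref{Rk} gives $R^d\ge C^{-1}k^{-2\theta d}\,2^{(2\theta-1)k-d\sqrt k}$. As $d<2$, it follows that $u_i\in H^d(G)$. Thus $\dim H^d(G)\ge N+1$, and equality holds by Theorem \ref{main}. This proves (a).

The heights in $B(R)$ satisfy $2^{h}\le2^{(\theta-1)k+o(k)}\le R^{1-1/\theta+o(1)}$. By Lemma \ref{lift}, $\widetilde G$ is a stationary graph of bounded degree with growth order at most
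\[
1-\frac1\theta+\frac N\theta=1+(N-1)(2-d),
\]
and $\dim H^d(\widetilde G)\ge N+1$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{fail}]
Take $I=\{0,1,2,\dots\}$. Select all $0$-lines and leave their edges unchanged, with weight $1$. For $i\ge1$, select the $i$-lines on which $v_2(x_0+\omega_0)=i^2$, and replace each of their edges of level $k$ by a $(2^{k^3},\infty)$-wire. Every lattice point lies on at most two selected lines, so the degrees are at most $4$. The network is connected, because any coordinate $x_i$ can be changed after moving along a $0$-line to a suitable value of $x_0$. A wire of level $k$ has total weight at most $C(k^3+1)$, so Lemma \ref{layer} applies.

A vertex at distance $r$ from $0$ has height at most $\log_2(1+r)$. Hence every edge at this vertex has $1/c\le1+r$, and
\[
|u_i(v)|\le(1+\dist(0,v))^2\qquad\text{for all }i\text{ and }v.
\]
Therefore $\dim H^2(G)=\infty$.

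Consider a ball $B$ of radius $R\ge2$ about any lattice point. On it, $x_0$ takes at most $2R+1$ consecutive values. For at most one of them does $v_2(x_0+\omega_0)$ exceed $\log_2(2R)$. So at most $1+\sqrt{\log_2(2R)}$ of the coordinates $x_i$, $i\ge1$, vary on $B$. Let $k$ be the least integer with $2^{k^3}>R$. No path of length $R$ traverses a wire of level $k$ or more in a direction $i\ge1$. By \eqref{level}, each of the varying coordinates $x_i$, $i\ge 1$, takes at most $2^k$ values, and $k\le1+(\log_2R)^{1/3}$. The number of lattice points in $B$ is thus at most
\[
(2R+1)\exp\big(C(\log R)^{5/6}\big)=R^{1+o(1)}.
\]
Every other vertex of $B$ lies on a wire, within distance $R$ of an end that belongs to $B$. Each wire therefore contributes $O(R)$ to $|B|$ and $O(\log R)$ to $c(B)$. Hence
\[
|B|\le R^{2+o(1)},\qquad c(B)\le R^{1+o(1)}.
\]
In particular, $G$ has growth order at most $1$.

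By Lemma \ref{lift}, $\widetilde G$ is stationary, has degrees at most $4$, and $\dim H^2(\widetilde G)=\infty$. Since $2^{h^*}\le1+R$ on $B$, its balls of radius $R$ centred over lattice points have at most $R^{2+o(1)}$ vertices. Any ball of radius $R$ that contains a vertex over a lattice point lies in such a ball of radius $2R$. Any other ball of radius $R$ projects to at most $2R+1$ consecutive vertices of one wire. On these, $2^{h^*-h(w)}\le2(1+2R)$ by \eqref{wire}, so the ball has $O(R^2)$ vertices by Lemma \ref{lift}(iii). All these bounds are deterministic, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} S. Armstrong and P. Dario, Elliptic regularity and quantitative homogenization on percolation clusters, \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{BFO} P. Bella, B. Fehrman and F. Otto, A Liouville theorem for elliptic systems with degenerate ergodic coefficients, \emph{Ann. Appl. Probab.} 28 (2018).

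\bibitem{BC} I. Benjamini and N. Curien, Ergodic theory on stationary random graphs, \emph{Electron. J. Probab.} 17 (2012).

\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, Disorder, entropy and harmonic functions, \emph{Ann. Probab.} 43 (2015), 2332--2373.

\bibitem{Ca} T. K. Carne, A transmutation formula for Markov chains, \emph{Bull. Sci. Math.} 109 (1985).

\bibitem{CM1} T. H. Colding and W. P. Minicozzi II, Harmonic functions on manifolds, \emph{Ann. of Math.} 146 (1997), 725--747.

\bibitem{CM2} T. H. Colding and W. P. Minicozzi II, Weyl type bounds for harmonic functions, \emph{Invent. Math.} 131 (1998).

\bibitem{De} T. Delmotte, Harnack inequalities on graphs, \emph{S\'emin. Th\'eor. Spectr. G\'eom.} 16 (1997--1998).

\bibitem{Fe} W. Feller, \emph{An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed., Wiley, 1971.

\bibitem{GLP} S. Ganguly, J. R. Lee and Y. Peres, Diffusive estimates for random walks on stationary random graphs of polynomial growth, \emph{Geom. Funct. Anal.} 27 (2017).

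\bibitem{Gr} M. Gromov, Groups of polynomial growth and expanding maps, \emph{Publ. Math. IH\'ES} 53 (1981), 53--73.

\bibitem{GHH} Q. Guo, X. Huang and Y. C. Huang, Nonnegative Bakry--\'Emery curvature on bounded-degree graphs implies volume doubling and Poincar\'e inequalities, arXiv:2607.15522.

\bibitem{OR} \emph{Harmonic functions on graphs with nonnegative Ollivier--Ricci curvature}, preprint, arXiv:2612.13096.

\bibitem{HJ} B. Hua and J. Jost, Polynomial growth harmonic functions on groups of polynomial volume growth, arXiv:1201.5238.

\bibitem{In} P. Indyk, Stable distributions, pseudorandom generators, embeddings, and data stream computation, \emph{J. ACM} 53 (2006).

\bibitem{Kl} B. Kleiner, A new proof of Gromov's theorem on groups of polynomial growth, \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{Kr} N. V. Krylov, \emph{Controlled Diffusion Processes}, Springer, 1980.

\bibitem{KT} H.-J. Kuo and N. S. Trudinger, Linear elliptic difference inequalities with random coefficients, \emph{Math. Comp.} 55 (1990).

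\bibitem{La} G. F. Lawler, Weak convergence of a random walk in a random environment, \emph{Comm. Math. Phys.} 87 (1982).

\bibitem{Li} P. Li, Harmonic sections of polynomial growth, \emph{Math. Res. Lett.} 4 (1997).

\bibitem{LT} P. Li and L.-F. Tam, Linear growth harmonic functions on a complete manifold, \emph{J. Differential Geom.} 29 (1989).

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{MPTY} T. Meyerovitch, I. Perl, M. Tointon and A. Yadin, Polynomials and harmonic functions on discrete groups, \emph{Trans. Amer. Math. Soc.} 369 (2017).

\bibitem{Va} N. Th. Varopoulos, Long range estimates for Markov chains, \emph{Bull. Sci. Math.} 109 (1985).

\end{thebibliography}

\end{document}
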